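\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\E}{\mathbf E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rem}{\mathcal R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ent}{Ent}

\title[Sharp Buser and P\'olya inequalities]{The sharp Buser and P\'olya inequalities\\ in non-negatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

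\begin{document}

\begin{abstract}
We prove that on a compact weighted manifold with $\Ric\ge0$ the optimal $L^p$--$L^r$ Poincar\'e constants, divided by their values on an interval, are monotone in the exponents. This holds for the Neumann problem when the boundary is convex or empty, and for the Dirichlet problem when it is mean convex. One special case is Buser's inequality with its best constant, $\lambda_1\le\pi^2h^2/4$. Another is the conjectured bound $\lambda_1T\le\pi^2|\Omega|/12$ for the P\'olya functional of a convex domain, in every dimension. Equality forces an isometric splitting. The proof applies Bochner's inequality along the gradient lines of an extremal function $u$ to the density $|\nabla u|^p+|u|^r$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Cheeger constant, the spectral gap, the torsional rigidity and the diameter all measure how large a function can be in terms of its gradient. They differ only in the norms that are used. Some comparisons among them hold on every space, the best known being Cheeger's inequality $\lambda_1\ge h^2/4$ \cite{Che}. The reverse comparisons need a curvature assumption, and it is natural to ask for their best constants.

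We show that under non-negative Ricci curvature a two-parameter family of these reverse comparisons has one and the same extremal space, the interval.

\subsection*{The technical picture}
Our starting point is the proof by Ketterer, Kitabeppu and Lakzian \cite{KKL} of rigidity in the Zhong--Yang inequality. They localize the problem to one-dimensional needles, which in their situation are the gradient lines of the eigenfunction $u$. They then integrate Bochner's inequality to show that the Sobolev density $\alpha=|\nabla u|^2+u^2$ is constant, and deduce a splitting.

We apply this scheme to spaces that are not extremal. The gradient lines are then curved and $\alpha$ is not constant. What survives is an inequality for the way $\alpha$ is shared between its two summands. It comes from integrating Bochner's inequality against a particular weight, and the main difficulty is to show that this weight gives the correct sign to every error term. The resulting inequality controls the derivative of the Poincar\'e constant with respect to the exponents.

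\subsection*{Earlier work}
\subsubsection*{Reverse Cheeger bounds}
Buser \cite{Bus} proved that $\lambda_1\le10h^2$ on closed manifolds with $\Ric\ge0$. Agol refined his method by a Sturm--Liouville comparison; see \cite{Ben}. Ledoux \cite{Led} gave a semigroup proof that covers weighted manifolds and yields the constant $2e^2/(e-1)^2\approx5.01$, as noted in \cite{Liu}. De Ponti and Mondino \cite{DM} found an inequality on $\mathrm{RCD}(K,\infty)$ spaces that is sharp for $K>0$. For $K=0$ their constant is
\[
\frac4\pi\,\inf_{t>0}\frac{t}{(1-e^{-t})^2}\approx3.13 .
\]
This is the best value we know of, whereas the circle only shows that the constant is at least $\pi^2/4\approx2.47$. E.~Milman \cite{Mil} proved that Poincar\'e constants with different exponents are comparable, with dimension-free but non-sharp factors.

For the Dirichlet problem on convex sets, the sharp reverse Cheeger inequality is due to Parini \cite{Par} in the plane and to Brasco \cite{Bra} in general. Briani, Buttazzo and Prinari \cite{BrBP} studied the ratio of the first eigenvalues of two different $p$-Laplacians. They bounded its supremum over convex sets, but did not determine it for general exponents.

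\subsubsection*{The P\'olya functional}
Let $T(\Omega)$ be the torsional rigidity of $\Omega\subset\R^d$ and $\lambda_1(\Omega)$ its first Dirichlet eigenvalue. P\'olya's inequality says that $\lambda_1T/|\Omega|\le1$ \cite{PS}. Van den Berg, Ferone, Nitsch and Trombetti \cite{BFNT1} showed that $1$ is optimal among all domains but not among convex ones. The supremum over convex sets is conjectured to be $\pi^2/12$; see \cite{BFNT1,BFNT2} for the plane and \cite{BBP} for every dimension. The conjecture has been verified for special shapes, including triangles and rectangles \cite{BFNT2,BM}. The general bounds we know of are only slightly below $1$ \cite{BFNT1,Fto}.

\subsubsection*{Diameter bounds and rigidity}
Sharp lower bounds in terms of the diameter are due to Payne--Weinberger \cite{PW}, Zhong--Yang \cite{ZY} and, for the $p$-Laplacian, Valtorta \cite{Val}. Proofs by needle decomposition are in \cite{Kla,CM}, and the equality case is treated in \cite{HW,Val,KKL}. The Dirichlet counterparts are the Hersch--Protter inequality \cite{Her,Pro} and Makai's inequality in the form of \cite{PZ}. In the terminology below, each of these compares a finite gradient exponent with the exponent $\infty$.

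\subsection*{Main result}
Let $(M,g)$ be a compact connected smooth Riemannian manifold with smooth, possibly empty, boundary. Let $\m=e^{-V}\mathrm{vol}$ be a probability measure with $V$ smooth, and assume
\[
\Ric_V:=\Ric+\Hess V\ge0 .
\]
Write $\nu$ for the outer normal and $\mathrm{II}(X,X)=\langle\nabla_X\nu,X\rangle$. We treat two cases together.
\begin{itemize}
\item[(N)] The boundary is empty or $\mathrm{II}\ge0$. A function is admissible if it is Lipschitz and non-constant, and $[f]_r:=\min_{c\in\R}\|f-c\|_{L^r(\m)}$.
\item[(D)] The boundary is non-empty and $\tr\mathrm{II}-\partial_\nu V\ge0$. Admissible functions must also vanish on $\partial M$, and $[f]_r:=\|f\|_{L^r(\m)}$.
\end{itemize}
For $1\le r\le p\le\infty$ put
\[
\Lambda_{p,r}:=\inf_{f\text{ admissible}}\frac{\|\nabla f\|_{L^p(\m)}}{[f]_r},
\qquad
\pi_{p,r}:=\frac{2\,\gamma(1/r)\,\gamma(1-1/p)}{\gamma(1+1/r-1/p)},
\]
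where $\gamma(t)=\Gamma(1+t)\,t^{-t}$ and $\gamma(0)=1$. We will see that $\pi_{p,r}$ is the value of $\Lambda_{p,r}$ on the unit interval, in both cases. For example,
\[
\pi_{1,1}=\pi_{\infty,\infty}=2,\qquad \pi_{2,2}=\pi,\qquad \pi_{2,1}=\pi_{\infty,2}=\sqrt{12}.
\]
We order the pairs of exponents by
\[
(p,r)\preceq(p',r')\quad\Longleftrightarrow\quad p\le p'\quad\text{and}\quad\frac1{r'}-\frac1{p'}\le\frac1r-\frac1p .
\]

\begin{theorem}\label{thm:main}
In both cases \textup{(N)} and \textup{(D)},
\begin{equation}\label{eq:main}
\frac{\Lambda_{p',r'}}{\pi_{p',r'}}\le\frac{\Lambda_{p,r}}{\pi_{p,r}}\qquad\text{whenever }(p,r)\preceq(p',r').
\end{equation}
The same holds on every bounded convex domain in $\R^d$ with normalized Lebesgue measure. The constants are optimal in every dimension.
\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Suppose that equality holds in \eqref{eq:main} on $M$ for two distinct pairs with $p<\infty$, and let $1/L$ be the common value. Then a dense open subset of $M$ is isometric to a product $I\times\Sigma$, with $\Sigma$ compact and $V$ constant along $I$. In case \textup{(N)}, $I=(-L/2,L/2)$. In case \textup{(D)}, $I=[0,L/2)$ and $\Sigma=\partial M$.
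\end{theorem}

The manifold $\Sigma$ may be disconnected, as it is when $M$ is a circle. Unlike \cite{KKL} and \cite{DM}, we do not treat general $\mathrm{RCD}$ spaces.

\subsection*{Road map}
\begin{enumerate}
\item We take an extremal function $u$ for $\Lambda_{p,r}$ and set $\alpha=|\nabla u|^p+|u|^r$ and $x=|u|^r/\alpha$. This first integral is classical for quasilinear equations \cite{PP,Val}. On the interval, $\alpha$ is constant and $x$ has a beta distribution.
\item Along the gradient lines of $u$, the measure satisfies the Riccati inequality of a needle up to a divergence term.
\item We integrate that inequality against a weight $\alpha^{2s-1}\varphi(x)$, where $s=1+1/r-1/p$. For two concave functions $G$, this shows that the $\alpha\m$-average of $G(x)$ is at least its value on the interval.
\item These two averages govern the derivatives of $\log\Lambda_{p,r}$ in the two extreme directions of the order $\preceq$. Passing between norms and entropies by differentiating in the exponent is an idea of Gross \cite{Gro}.
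\item In the equality case $\alpha$ is constant and the gradient lines are parallel, which gives the splitting as in \cite{HW,KKL}.
\end{enumerate}

\subsection*{Main consequences}
\begin{corollary}[Sharp Buser inequality]
In case \textup{(N)}, and on bounded convex domains, the first non-zero eigenvalue and the Cheeger constant $h=\inf_E\mathrm{Per}(E)/\min\{\m(E),1-\m(E)\}$ satisfy
\[
\lambda_1\le\frac{\pi^2}{4}\,h^2 .
\]
The constant is optimal in every dimension, and equality on $M$ forces the splitting of Theorem~\ref{thm:rigid}.
\end{corollary}
\begin{proof}
We have $\Lambda_{2,2}^2=\lambda_1$, and $\Lambda_{1,1}=h$ by the coarea formula. Use $(1,1)\preceq(2,2)$.
\end{proof}

\begin{corollary}[The supremum of the P\'olya functional]
If $\Omega\subset\R^d$ is a bounded domain that is convex, or smooth and mean convex, then
\[
\frac{\lambda_1(\Omega)\,T(\Omega)}{|\Omega|}\le\frac{\pi^2}{12}.
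\]
The constant is optimal in every dimension. The inequality is strict if $d\ge2$ and $\partial\Omega$ is smooth.
\end{corollary}
\begin{proof}
Since $T=\sup_f(\int f)^2/\int|\nabla f|^2$ over functions vanishing on $\partial\Omega$, case (D) gives $\Lambda_{2,1}^2=|\Omega|/T$. Use $(2,1)\preceq(2,2)$. By Theorem~\ref{thm:rigid}, equality would make a smooth boundary totally geodesic, which is impossible for $d\ge2$.
\end{proof}

The conjectured lower bound for this functional in \cite{BFNT1,BBP} is a separate question, which we do not address.

\begin{corollary}[Comparison of $p$-Laplacians]
Let $\lambda_{1,p}$ be the first Dirichlet, or first non-zero Neumann, eigenvalue of the $p$-Laplacian. For $1<q<p<\infty$, the supremum of $\lambda_{1,p}^{1/p}/\lambda_{1,q}^{1/q}$ over bounded convex domains in $\R^d$ is $\pi_{p,p}/\pi_{q,q}$.
\end{corollary}
\begin{proof}
We have $\lambda_{1,p}=\Lambda_{p,p}^p$ and $(q,q)\preceq(p,p)$.
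\end{proof}

The constant $\Lambda_{\infty,\infty}$ is $2/\diam M$ in case (N) and the reciprocal of the inradius in case (D). So the relation $(p,r)\preceq(\infty,\infty)$ recovers the diameter and inradius bounds recalled above. Likewise $(2,1)\preceq(\infty,2)$ recovers Makai's inequality $T(\Omega)\le\int_\Omega\mathrm{dist}(\cdot,\partial\Omega)^2$.

\subsection*{Organization}
\S\ref{sec:prelim} collects the facts we need about the model, extremal functions and gradient lines. \S\ref{sec:analysis} proves the comparison for the density $\alpha$, and \S\ref{sec:split} treats its equality case. The two theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\dv X=\dv_gX-\langle\nabla V,X\rangle$ is the weighted divergence, and $\Lc(p,r):=\Lambda_{p,r}/\pi_{p,r}$.

\subsection{The exponents and the one-dimensional model}\label{ss:model}
We use the coordinates
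\[
a=1-\frac1p,\qquad \beta=\frac1r,\qquad s=a+\beta .
\]
The range $1\le r\le p\le\infty$ is the triangle $\{a\le1,\ \beta\le1,\ s\ge1\}$, and the order $\preceq$ reads $a\le a'$, $s'\le s$. We call a pair \emph{regular} if $a,\beta\in(0,1)$, that is, if $1<r\le p<\infty$.

For a regular pair and $x\in(0,1)$ define
\[
k=x^\beta(1-x)^a,\qquad \rho=x^{\beta-1}(1-x)^{a-1},\qquad \bar x=\frac\beta s,\qquad \E F=\frac{\int_0^1F\rho\,dx}{\int_0^1\rho\,dx}.
\]
Then
\begin{equation}\label{eq:kprime}
k'=s(\bar x-x)\rho ,
\end{equation}
and in particular $\E x=\bar x$. We will use the two functions
\[
G_1(x)=\log x,\qquad G_2(x)=(1-x)\log\frac{x}{1-x}.
\]
Both are strictly concave and tend to $0$ at $x=1$. Let $\Psi=\Gamma'/\Gamma$. Differentiating the beta integral $B(\beta,a)=\int_0^1\rho$ in its parameters gives
\begin{equation}\label{eq:means}
\E G_1=\Psi(\beta)-\Psi(s),\qquad \E G_2=(1-\bar x)\big(\Psi(\beta)-\Psi(1+a)\big).
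\end{equation}
Now $(\log\gamma)'(t)=\Psi(1+t)-\log t-1$ and $\Psi(1+t)=\Psi(t)+1/t$. With $\kappa:=a/\beta=(1-\bar x)/\bar x$, it follows that
\begin{align}
\partial_\beta\log\pi_{p,r}&=\E G_1+r(1-\bar x)-\log\bar x,\label{eq:dpi1}\\
(\partial_a-\partial_\beta)\log\pi_{p,r}&=-\frac{\E G_2}{1-\bar x}-r-\log\kappa.\label{eq:dpi2}
\end{align}

The increasing solution of $|u_0'|^p+|u_0|^r=1$ goes from $0$ to $1$ in time
\begin{equation}\label{eq:ell}
\ell=\int_0^1(1-t^r)^{-1/p}\,dt=\beta B(\beta,a).
\end{equation}
During this time $x=u_0^r$ has density proportional to $\rho$. By odd or even reflection, $u_0$ gives an admissible function for (N) or (D) on an interval of length $2\ell$. Its quotient is
\begin{equation}\label{eq:model}
(1-\bar x)^{1-a}\,\bar x^{-\beta}=\frac{\pi_{p,r}}{2\ell}.
\end{equation}

\subsection{Dependence on the exponents}
The argument for the next lemma is standard; compare \cite{Lin}.

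\begin{lemma}\label{lem:cont}
As a function of $(a,\beta)$, $\Lc$ is upper semicontinuous on the triangle and continuous at every pair with $p>1$.
\end{lemma}
\begin{proof}
The function $\pi_{p,r}$ is continuous, and so is the quotient of any fixed admissible function. This gives upper semicontinuity.

Let $(p_j,r_j)\to(p,r)$ with $p>1$ and $\Lambda_{p_j,r_j}\to\Lambda_*$. Take almost minimizers $f_j$ with $[f_j]_{r_j}=1$, of mean zero in case (N). By H\"older's inequality, $\limsup\|\nabla f_j\|_t\le\Lambda_*$ for every $t<p$. Hence a subsequence converges to some $f$ weakly in $W^{1,t}$ for all $1<t<p$. By the compact Sobolev embedding it also converges in $L^q$ for some $q>p$, or uniformly if $p=\infty$. Thus $\|\nabla f\|_p\le\Lambda_*$ and $[f]_r=1$, and $f$ has zero trace in case (D). If $p=\infty$ then $f$ is admissible, and otherwise it is a $W^{1,p}$ limit of admissible functions. So $\Lambda_{p,r}\le\Lambda_*$.
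\end{proof}

\subsection{Extremal functions}\label{ss:extremal}
Fix a regular pair. By compactness, $\Lambda_{p,r}$ is attained by some $u\in W^{1,p}$. In case (N) we subtract a constant so that $[u]_r=\|u\|_r$. In case (D) we take $u\ge0$. Put
\[
v=|\nabla u|,\qquad \alpha=v^p+|u|^r,\qquad x=\frac{|u|^r}{\alpha}\quad\text{on }\{\alpha>0\}.
\]
Products $\alpha F(x)$ are understood to vanish on $\{\alpha=0\}$.

Multiplying $g$ by a constant, with $\m$ fixed, preserves the hypotheses and multiplies all the $\Lambda_{p,r}$ by a common factor. After scaling $u$ and then $g$, we may assume
\begin{equation}\label{eq:norm}
\int|u|^r\dm=\bar x,\qquad \int v^p\dm=1-\bar x,\qquad\text{hence}\quad\int\alpha\dm=1 .
\end{equation}
We call such a $u$ a \emph{normalized extremal}. It is a weak solution of
\begin{equation}\label{eq:EL}
\dv(v^{p-2}\nabla u)=-\kappa|u|^{r-2}u
\end{equation}
with the Neumann or Dirichlet condition.

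We use the following standard regularity. Since $r\le p$, Moser iteration shows that $u$ is bounded. Bounded weak solutions of \eqref{eq:EL} with either boundary condition are $C^{1,\theta}$ up to the boundary for some $\theta>0$ \cite[Theorems 1 and 2]{Lie}. On the relatively open set
\[
U=\{v>0\}\subset M
\]
the equation is locally uniformly elliptic with H\"older data. Schauder theory then gives $u\in C^2(U)$, boundary points included.

\begin{lemma}\label{lem:log}
The function $v^p\log|u|$ is integrable, and
\[
\int v^p\log|u|^r\dm=\kappa\int|u|^r\log|u|^r\dm-r(1-\bar x).
\]
In particular $\alpha G_1(x)$ and $\alpha G_2(x)$ are integrable.
\end{lemma}
\begin{proof}
Test \eqref{eq:EL} with $\frac r2u\log(u^2+\varepsilon^2)$ and let $\varepsilon\downarrow0$. Use monotone convergence and the fact that $v=0$ almost everywhere on $\{u=0\}$.
\end{proof}

\subsection{Gradient lines as needles}
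On $U$ let $n=\nabla u/v$, and let $P$ be the orthogonal projection onto $n^\perp$. The second fundamental form and the weighted mean curvature of the level sets of $u$ are
\[
A=\frac{P\,(\Hess u)\,P}{v},\qquad H=\dv n .
\]
Moreover $\nabla_nn=P\nabla v/v$. If $\m$ is disintegrated along the integral curves of $n$, then $H$ is the logarithmic derivative of the conditional density. On geodesic needles that density is log-concave. The next lemma, a form of Bochner's identity, is the substitute for curved ones.

\begin{lemma}\label{lem:riccati}
The field $Y=Hn-\nabla_nn$ satisfies
\begin{equation}\label{eq:riccati}
\dv Y=H^2-|A|^2-\Ric_V(n,n)\quad\text{in }U,\qquad \langle Y,\nu\rangle\ge0\quad\text{on }U\cap\partial M .
\end{equation}
The first identity means that Green's formula holds for $\Phi Y$ whenever $\Phi\in W^{1,1}$ is continuous with compact support in $U$.
\end{lemma}
\begin{proof}
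Every smooth vector field $X$ satisfies
\[
\dv(\nabla_XX)=X(\dv X)+\tr(\nabla X\circ\nabla X)+\Ric_V(X,X).
\]
For smooth $u$ take $X=n$. Since $\nabla n=P(\Hess u)/v$, the trace equals $|A|^2$, and the identity follows. Its integrated form involves only two derivatives of $u$, so it extends to $u\in C^2(U)$ by approximation.

In case (N), $n$ is tangent to $\partial M$ and $\langle Y,\nu\rangle=\mathrm{II}(n,n)$. In case (D), $n=-\nu$ and $\langle Y,\nu\rangle=\tr\mathrm{II}-\partial_\nu V$.
\end{proof}

\section{Analysis of the extremal functions}\label{sec:analysis}

This section is devoted to the following comparison.

\begin{theorem}\label{thm:key}
Let $u$ be a normalized extremal for a regular pair. Then
\begin{equation}\label{eq:key}
\int\alpha\,G_i(x)\dm\ge\E G_i,\qquad i=1,2 .
\end{equation}
If equality holds for at least one $i$, then $\nabla n=0$, $\langle\nabla V,n\rangle=0$ and $\nabla\alpha=0$ on $U$.
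\end{theorem}

Fix $i$ and set
\[
G(x)=G_i(x)-\frac{1-x}{1-\bar x}\,\E G_i .
\]
Then $G$ is strictly concave, $G(1)=0$ and $\E G=0$. Jensen's inequality gives $G(\bar x)>0$. By \eqref{eq:norm}, the claim \eqref{eq:key} is equivalent to $\int\alpha G(x)\dm\ge0$.

\subsection{Construction of the weight}
On $(0,1)$ define
\[
w(x)=\int_x^1G\rho,\qquad Q(x)=2\int_x^1kG\rho,\qquad \varphi=Q-kw,\qquad J=k'\varphi-k\varphi' .
\]
The functions $w$, $Q$ and $\varphi$ extend continuously to $[0,1]$, and $w(0)=0$. Differentiating, we find
\begin{equation}\label{eq:odes}
w'=-G\rho,\qquad \varphi'=kw'-k'w,\qquad J=k'Q+k^2G\rho .
\end{equation}

\begin{lemma}\label{lem:weight}
We have $J>0$ on $(0,1)$ and $\varphi>0$ on $[0,1)$. Moreover, for some constant $C$,
\begin{equation}\label{eq:tail}
\frac{\big(|w|+(1-x)^{-a}\varphi\big)^2}{\varphi}\le C\,(1-x)\log\frac{e}{1-x}\qquad\text{on }[0,1).
\end{equation}
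\end{lemma}
\begin{proof}
\emph{Step 1: $Q(0)>0$.} We use the crossing argument of \cite{KN}. Let $c=\E k$. The function $k$ vanishes at both ends, increases up to $\bar x$ and then decreases. So $k-c$ is positive on an interval $(x_1,x_2)$ with $0<x_1<x_2<1$, and negative outside its closure.

By \eqref{eq:kprime},
\[
s\int_0^1(\bar x-x)(k-c)\rho=\int_0^1(k-c)k'=0 .
\]
Hence $(k-c)\rho$ is orthogonal to all affine functions. Let $l$ be the affine function that agrees with $G$ at $x_1$ and $x_2$. By strict concavity, $G-l$ has the sign of $k-c$. Since $\E G=0$,
\[
\tfrac12Q(0)=\int_0^1(k-c)G\rho=\int_0^1(k-c)(G-l)\rho>0 .
\]

\emph{Step 2: $J>0$.} For $x\ne\bar x$ put $\vartheta=G/(s(\bar x-x))$, so that $k'\vartheta=G\rho$. By \eqref{eq:odes},
\[
\frac J{k'}=Q+k^2\vartheta,\qquad \Big(\frac J{k'}\Big)'=k^2\vartheta'=k^2\,\frac{G(x)+G'(x)(\bar x-x)}{s(\bar x-x)^2}.
\]
By concavity, the last numerator is at least $G(\bar x)>0$. So $J/k'$ is strictly increasing on each of $(0,\bar x)$ and $(\bar x,1)$.

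Its limit at $0$ is $Q(0)>0$, so it is positive on $(0,\bar x)$, where $k'>0$. Its limit at $1$ is $0$, so it is negative on $(\bar x,1)$, where $k'<0$. Thus $J>0$ on both intervals. At $\bar x$ we have $J=k^2G\rho>0$.

\emph{Step 3: the bounds on $\varphi$.} Let $y=1-x\to0$. Then $G\sim c_0\,y\,\omega(y)$ with $c_0>0$, where $\omega=1$ if $i=1$ and $\omega=\log(1/y)$ if $i=2$. For $i=1$, the sign of $c_0$ follows from concavity and $G(\bar x)>0=G(1)$. Integration gives
\[
w\sim\frac{c_0\,y^{a+1}\omega}{a+1},\qquad Q\sim\frac{2c_0\,y^{2a+1}\omega}{2a+1},\qquad \varphi\sim\frac{c_0\,y^{2a+1}\omega}{(a+1)(2a+1)} .
\]
In particular $\varphi/k\to0$ as $x\to1$. Since $(\varphi/k)'=-J/k^2<0$, we get $\varphi>0$ on $(0,1)$. Also $\varphi(0)=Q(0)>0$. The asymptotics give \eqref{eq:tail} near $x=1$, and continuity gives it elsewhere.
\end{proof}

\subsection{A divergence identity}
On $U$ define
\[
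W=\sgn(u)\,\alpha^sw(x),\qquad \Phi=\alpha^{2s-1}\varphi(x),\qquad Z=\kappa Wn-\Phi Y .
\]
Since $w(0)=0$, both $W$ and $\Phi$ are continuous on $U$, and they are $C^1$ where $u\neq0$. Near a point of the regular hypersurface $U\cap\{u=0\}$ we have
\[
|\nabla x|\le Cx^{1-\beta},\qquad |w'|+|\varphi'|\le Cx^{\beta-1}(1+|\log x|).
\]
So the gradients of $W$ and $\Phi$ are $O(1+|\log|u||)$ there, and $W,\Phi\in W^{1,1}_{\rm loc}(U)$.

Put
\[
\widetilde J=\frac1\rho\Big(J+(s-1)\frac{k\varphi}{x}\Big).
\]
This function is positive on $(0,1)$, by Lemma~\ref{lem:weight} and because $s\ge1$.

\begin{proposition}\label{prop:div}
Almost everywhere in $U$ we have $\dv Z=-\kappa r\,\alpha G(x)+\Rem$, where
\[
\Rem=\alpha^{2s-1}\Big[\frac{\widetilde J}{a}H^2+\varphi\big(|A|^2+\Ric_V(n,n)\big)+p\,(a\varphi+\widetilde J)\frac{|P\nabla v|^2}{v^2}\Big]\ge0 .
\]
On $U\cap\partial M$ we have $\langle Z,\nu\rangle\le0$.
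\end{proposition}
\begin{proof}
The field $Z$ is unchanged when $u$ is replaced by $-u$, so it suffices to compute where $u>0$. Equation \eqref{eq:EL} reads
\begin{equation}\label{eq:dnv}
\partial_nv=-\frac{v}{p-1}\,(H+\kappa\tau),\qquad \tau=u^{r-1}v^{1-p}=\alpha^{1-s}x^{1-\beta}(1-x)^{-a}.
\end{equation}
Put $\eta=H/a$. Since $\kappa=r(p-1)/p$, we get $\partial_n(v^p)=-ru^{r-1}v-\eta v^p$. Therefore
\begin{equation}\label{eq:dnalpha}
\partial_n\alpha=-\eta\,\alpha(1-x),\qquad \partial_nx=\frac1\rho\big(r\alpha^{1-s}+\eta k\big).
\end{equation}
We also have $k'/\rho=s(1-x)-a$ and $k/\rho=x(1-x)$. For $t\in\R$ and $f\in C^1(0,1)$, these formulas give
\begin{equation}\label{eq:master}
\dv\big(\alpha^tf(x)\,n\big)=\frac{\alpha^t}{\rho}\Big[r\alpha^{1-s}f'+\eta\Big(kf'-k'f-(t-s)\frac{kf}x\Big)\Big].
\end{equation}
Apply this with $(t,f)=(s,w)$ and with $(t,f)=(2s-1,\varphi)$. By \eqref{eq:odes},
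\begin{equation}\label{eq:two}
\dv(Wn)=-r\alpha G+\eta\,\frac{\alpha^s\varphi'}\rho,\qquad
\dv(\Phi n)=r\,\frac{\alpha^s\varphi'}\rho-\eta\,\alpha^{2s-1}\widetilde J .
\end{equation}

Now regard $\Phi$ as a function of $u$ and $v$. From $v\,\partial_v\alpha=p\alpha(1-x)$ and $v\,\partial_vx=-px(1-x)$ we obtain
\[
v\,\partial_v\Phi=p\,\alpha^{2s-1}\big[(2s-1)(1-x)\varphi-x(1-x)\varphi'\big]=p\,\alpha^{2s-1}(a\varphi+\widetilde J).
\]
Since $P\nabla u=0$, Lemma~\ref{lem:riccati} yields
\[
\dv(\Phi Y)=H\dv(\Phi n)-\Phi\big(|A|^2+\Ric_V(n,n)\big)-\partial_v\Phi\,\frac{|P\nabla v|^2}{v}.
\]
Subtract this from $\kappa\dv(Wn)$ and insert \eqref{eq:two}. The terms containing $\varphi'$ cancel because $\kappa\eta=rH$. What remains is the stated formula.

On the boundary, $\langle n,\nu\rangle=0$ in case (N) and $W=0$ in case (D). In both cases $\langle Z,\nu\rangle=-\Phi\langle Y,\nu\rangle\le0$.
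\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
It remains to cut off the critical set of $u$. Where $u>0$, formula \eqref{eq:dnv} gives
\[
\langle\nabla v,Z\rangle=-\frac v{p-1}(\kappa W-\Phi H)(H+\kappa\tau)+\Phi\,\frac{|P\nabla v|^2}v .
\]
Whatever the value of $H$,
\[
(\kappa W-\Phi H)(H+\kappa\tau)\le\frac{\kappa^2(W+\Phi\tau)^2}{4\Phi}.
\]
Combine this with \eqref{eq:tail} and the identity $\alpha(1-x)=v^p$. By symmetry the result also holds where $u<0$:
\begin{equation}\label{eq:cut}
-\langle\nabla v,Z\rangle\le C\,v^{p+1}\log\frac{e\,\alpha}{v^p}\qquad\text{a.e.\ in }U .
\end{equation}

Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The field $\chi(v/\varepsilon)Z$ has compact support in $U$ and non-positive flux through $\partial M$. By Proposition~\ref{prop:div} and \eqref{eq:cut}, for small $\varepsilon$,
\[
\int\chi(v/\varepsilon)\,\Rem\dm\le\kappa r\int\chi(v/\varepsilon)\,\alpha G(x)\dm+C\varepsilon^p\log\frac1\varepsilon .
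\]
Let $\varepsilon\downarrow0$. We use monotone convergence on the left, and dominated convergence with Lemma~\ref{lem:log} on the right. Outside $U$ we have $\alpha G(x)=0$, because $G(1)=0$. Hence
\[
\kappa r\int_M\alpha G(x)\dm\ge\int_U\Rem\dm\ge0,
\]
which proves \eqref{eq:key}.

If equality holds, then $\Rem=0$ almost everywhere. By continuity, $H$, $A$ and $P\nabla v$ vanish on $U$. The last two conditions say that $\nabla n=0$, and then $H=0$ gives $\langle\nabla V,n\rangle=0$. Finally $P\nabla\alpha=pv^{p-1}P\nabla v=0$, and $\partial_n\alpha=0$ by \eqref{eq:dnalpha}. \qed

\section{Isometric splitting}\label{sec:split}

\begin{proposition}\label{prop:split}
If equality holds in \eqref{eq:key} for some $i$, then the conclusion of Theorem~\ref{thm:rigid} holds with $L=1/\Lc(p,r)$.
\end{proposition}
\begin{proof}
We first show that $\alpha\equiv1$. On $U$ we have $\nabla(v^p)=-\nabla|u|^r$, which is bounded. Since $v^p$ is continuous on $M$ and vanishes outside $U$, it is Lipschitz, and so is $\alpha$. Almost everywhere on $M\setminus U$, both $\nabla(v^p)$ and $\nabla|u|^r$ vanish. Thus $\nabla\alpha=0$ almost everywhere on $M$, and \eqref{eq:norm} gives $\alpha\equiv1$.

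It follows that $U=\{|u|<1\}$. Its complement has empty interior by \eqref{eq:EL}. The set $\Sigma=\{u=0\}$ is a compact hypersurface, since $v=1$ on it. In case (D) it equals $\partial M$, because an interior zero of $u\ge0$ would be a critical point.

On $U$, the function
\[
f=\int_0^u(1-|t|^r)^{-1/p}\,dt
\]
satisfies $\nabla f=n$ and $|f|<\ell$, with $\ell$ as in \eqref{eq:ell}. The sets $\{|f|\le c\}$ with $c<\ell$ are compact. The field $n$ is tangent to $\partial M$ in case (N) and points inward in case (D). So its flow is a diffeomorphism from $I\times\Sigma$ onto $U$, where $I=(-\ell,\ell)$ or $I=[0,\ell)$ respectively. This map is an isometry because $n$ is parallel, and $V$ is constant along the flow. By \eqref{eq:norm} and \eqref{eq:model}, $2\ell=1/\Lc(p,r)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Differentiation in the exponents}
For bounded $F\ge0$ with $\int F\dm>0$, write
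\[
\Ent(F)=\frac{\int F\log F\dm}{\int F\dm}-\log\int F\dm .
\]
A direct computation gives $\partial_\beta\log\|f\|_{1/\beta}=-\Ent(|f|^{1/\beta})$ for bounded $f\not\equiv0$.

Let $u$ be a normalized extremal for a regular pair with coordinates $(a,\beta)$. For nearby $(a',\beta')$ define
\[
\mathcal Q(a',\beta')=\log\frac{\|\nabla u\|_{p'}}{\pi_{p',r'}\,[u]_{r'}} .
\]
Then $\log\Lc\le\mathcal Q$ on the triangle, with equality at $(a,\beta)$.

\begin{lemma}\label{lem:deriv}
The function $\mathcal Q$ is differentiable at $(a,\beta)$. Setting $\delta_i=\int\alpha G_i(x)\dm-\E G_i$, we have there
\[
-\partial_\beta\mathcal Q=-\delta_1-\int\alpha\log\alpha\dm\le-\delta_1\le0,\qquad
(\partial_a-\partial_\beta)\mathcal Q=-\frac{\delta_2}{1-\bar x}\le0 .
\]
\end{lemma}
\begin{proof}
In case (N) we first check that the minimization over constants does not affect the derivative. Let $F(r',c)=\int|u-c|^{r'}\dm$, and let $c_{r'}$ minimize $F(r',\cdot)$. By strict convexity, $c_{r'}\to c_r=0$ as $r'\to r$. Moreover
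\[
F(r',c_{r'})-F(r,c_{r'})\le F(r',c_{r'})-F(r,0)\le F(r',0)-F(r,0).
\]
Since $\partial_{r'}F$ is continuous, both bounds equal $(r'-r)\,\partial_{r'}F(r,0)+o(|r'-r|)$. So in both cases
\[
\partial_\beta\mathcal Q=\Ent(|u|^r)-\partial_\beta\log\pi_{p,r},\qquad \partial_a\mathcal Q=\Ent(v^p)-\partial_a\log\pi_{p,r}.
\]

Put $S=\bar x^{-1}\int|u|^r\log|u|^r\dm$, so that $\Ent(|u|^r)=S-\log\bar x$. Lemma~\ref{lem:log} says that
\begin{equation}\label{eq:S}
\int v^p\log|u|^r\dm=(1-\bar x)(S-r).
\end{equation}
Adding $\bar xS$ to both sides gives $\int\alpha\log|u|^r\dm=S-r(1-\bar x)$. Since $|u|^r=\alpha x$,
\[
\Ent(|u|^r)=\int\alpha\log\alpha\dm+\int\alpha G_1(x)\dm+r(1-\bar x)-\log\bar x .
\]
Subtracting \eqref{eq:dpi1} proves the first identity.

Next, $\alpha G_2(x)=v^p\log|u|^r-v^p\log v^p$. Hence \eqref{eq:S} gives
\[
\Ent(v^p)-\Ent(|u|^r)=-\frac1{1-\bar x}\int\alpha G_2(x)\dm-r-\log\kappa .
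\]
Subtracting \eqref{eq:dpi2} proves the second identity.

The signs follow from Theorem~\ref{thm:key} and from Jensen's inequality $\int\alpha\log\alpha\dm\ge0$.
\end{proof}

\subsection{Monotonicity}
Let $\mathbf e\preceq\mathbf e'$ be distinct pairs, and join them by a segment in the $(a,\beta)$ plane. Its direction is
\begin{equation}\label{eq:dir}
(a'-a)\,(1,-1)+(s-s')\,(0,-1),
\end{equation}
and both coefficients are non-negative.

If both pairs are regular, then so is every point of the segment. By Lemma~\ref{lem:deriv}, the upper right Dini derivative of $\log\Lc$ along the segment is non-positive everywhere. As $\Lc$ is continuous there, it is non-increasing.

In general, let $\mathbf o$ be the point $a=\beta=\frac12$. For $0<t<1$, the pairs $\mathbf e_t=(1-t)\mathbf e+t\mathbf o$ and $\mathbf e'_t=(1-t)\mathbf e'+t\mathbf o$ are regular, and $\mathbf e_t\preceq\mathbf e_t'$. Also $p'>1$, because $\mathbf e\ne\mathbf e'$. So Lemma~\ref{lem:cont} gives
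\[
\Lc(\mathbf e')=\lim_{t\downarrow0}\Lc(\mathbf e'_t)\le\limsup_{t\downarrow0}\Lc(\mathbf e_t)\le\Lc(\mathbf e).
\]
This proves \eqref{eq:main} on $M$.

\subsection{Convex domains}
Let $\Omega\ni0$ be a bounded convex domain, and choose smooth convex domains with $\Omega\subset\Omega_j\subset(1+1/j)\Omega$. It suffices to show that $\Lambda_{p,r}(\Omega_j)\to\Lambda_{p,r}(\Omega)$.

In case (D) this follows from inclusion and scaling, since $|\Omega_j|\to|\Omega|$. In case (N) with $r=\infty$ it follows from the convergence of the diameters.

In case (N) with $r<\infty$, extending Lipschitz test functions to $\R^d$ gives $\limsup\Lambda_{p,r}(\Omega_j)\le\Lambda_{p,r}(\Omega)$. Conversely, take almost minimizers $f_j$ on $\Omega_j$ with mean zero and $[f_j]_r=1$. The $\Omega_j$ are uniformly bi-Lipschitz to a ball. So the Sobolev--Poincar\'e inequality bounds $f_j$ in $L^t(\Omega_j)$ for some $t>r$, uniformly in $j$. Since $|\Omega_j\setminus\Omega|\to0$, the restrictions to $\Omega$ satisfy $[f_j]_r\to1$. This gives the reverse inequality.

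\subsection{Optimality}
On an interval of length $L$, formula \eqref{eq:model} and scaling give $\Lc\le1/L$ for regular pairs. By Lemma~\ref{lem:cont} this extends to all pairs with $p>1$, and for $(1,1)$ it is elementary. On the other hand, \eqref{eq:main} gives $\Lc\ge\Lc(\infty,\infty)=1/L$. So $\Lc\equiv1/L$ on the interval.

For case (N) in dimension $d$, take the box $(0,L)\times(0,\varepsilon)^{d-1}$ or the flat torus $\R/2L\mathbb Z\times(\R/\varepsilon\mathbb Z)^{d-1}$. Test functions of the first variable give $\Lc\le1/L$, and \eqref{eq:main} gives $\Lc\ge1/\diam$. The two bounds agree in the limit $\varepsilon\to0$.

For case (D), take $(0,L)\times(0,R)^{d-1}$ with $R>L$. Here $\Lc\ge\Lc(\infty,\infty)=1/L$. Multiplying one-dimensional test functions by a slowly varying cutoff in the other variables gives $\limsup_{R\to\infty}\Lc\le1/L$.

In each family the ratio of the two sides of \eqref{eq:main} tends to $1$. This completes the proof of Theorem~\ref{thm:main}. \qed

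\subsection{Proof of Theorem~\ref{thm:rigid}}
By monotonicity, $\Lc$ is constant on the segment joining the two pairs. The midpoint of the segment is regular. Indeed, $\beta$ is strictly decreasing along the segment, so $0<\beta<1$ at the midpoint. Then $s\ge1$ gives $a>0$ there, and $p<\infty$ gives $a<1$.

Take a normalized extremal for the midpoint. Its function $\mathcal Q$ lies above the constant $\log\Lc$ on the segment and touches it at the midpoint. So its derivative in the direction \eqref{eq:dir} vanishes. By Lemma~\ref{lem:deriv}, $\delta_1=0$ or $\delta_2=0$, and Proposition~\ref{prop:split} applies. \qed

\end{document}
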